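\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cont}{\mathrm{Cont}_0}
\newcommand{\tCont}{\widetilde{\mathrm{Cont}}_0}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Positive loops of contactomorphisms along open books and surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the binding of every open book supporting an orderable contact
manifold is orderable, and that non-orderability is preserved by surgery along
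subcritical isotropic spheres and loose Legendrian spheres. As applications,
connected sums of non-orderable manifolds are non-orderable, and so are open
books with flexible pages of dimension at least six, whatever their monodromy.
The latter answers a question of Courte and Massot in these dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper studies how a contractible positive loop of contactomorphisms passes
from one contact manifold to another. All contact structures are co-oriented.

Let $(M^{2n+1},\xi=\ker\alpha)$ be a closed contact manifold. A contact isotopy
$(f_t)$ is \emph{positive} if $\alpha(\partial_tf_t)>0$, and \emph{non-negative}
if $\alpha(\partial_tf_t)\geq0$. Eliashberg and Polterovich used non-negative
isotopies to define a bi-invariant relation on the universal cover $\tCont(M)$
of the identity component of the contactomorphism group. They call $M$
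\emph{orderable} when this relation is a partial order.

\begin{prop}\cite{EP}
A closed connected contact manifold is non-orderable if and only if it carries a
contractible positive loop of contactomorphisms.
\end{prop}

Holomorphic curves and generating functions show that many manifolds are
orderable, among them cosphere bundles \cite{EKP,CN}, standard lens spaces
\cite{GKPS} and boundaries of Liouville domains with non-zero symplectic
homology \cite{CCD}. Positive loops have to be built by hand, and the main
constructions are the following.

\begin{thm}\label{known}
These contact manifolds are non-orderable:
\begin{itemize}
\item[(i).] the boundary of $V\times\C^2$ for $V$ Liouville, and in particular
the standard sphere $\Sp^{2n+1}$ for $n\geq1$ \cite{EKP};
\item[(ii).] the boundary of $V\times\C$ for $V$ Weinstein of dimension at least
four, and Weinstein open books whose page is subcritical or has a smooth loose
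Legendrian as its skeleton \cite{HS};
\item[(iii).] an overtwisted contact structure on the sphere \cite{He}.
\end{itemize}
\end{thm}

Each of these uses a product structure, a special skeleton or a special Reeb
flow. None of them starts from an arbitrary positive loop.

For Legendrian submanifolds there is a general source of loops. Liu \cite{Liu}
proved that every loose Legendrian, in the sense of Murphy \cite{Mu}, lies in a
contractible positive loop of Legendrians. His aim was to transfer this to
contactomorphisms. He did so through the diagonal of the contact product, which
shows that a stronger form of orderability fails, but gives no loop of
contactomorphisms.

Contact manifolds are commonly built in two ways: as open books, from a binding
of lower dimension, and by surgery.

\begin{quest}
Do these two constructions preserve non-orderability?
\end{quest}

For open books the answer is always yes. This is a Lefschetz hyperplane
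principle for orderability.

\begin{thm}\label{binding}
Let $M$ be a closed connected contact manifold supported by an open book. If
some component of the binding is non-orderable, then $M$ is non-orderable.
\end{thm}

There is no hypothesis on the monodromy, and the page need not be Weinstein.

For surgery, the answer is yes in the flexible range. Call a closed isotropic
submanifold $S$ \emph{flexible in} an open set $O\supset S$ if $\dim S<n$, or if
$n\geq2$ and $S$ is a connected Legendrian which is loose in $O$.

\begin{thm}\label{surgery}
Let $M^{2n+1}$, $n\geq1$, be a closed non-orderable contact manifold, possibly
disconnected. Contact surgery along an isotropic sphere which is flexible in $M$
yields a non-orderable manifold.
\end{thm}

The difficulty is that a positive loop moves the attaching sphere around the
whole manifold. We show that the loop can be traded for one which leaves the
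sphere alone. This is where looseness is used.

\begin{thm}\label{confine}
Let $M$ be closed and non-orderable, and let $S$ be flexible in $O\subset M$.
There is a loop of contactomorphisms which is positive on $M\setminus O$, and
which is supported and contractible in $M\setminus S$.
\end{thm}

The following consequences are proved in the last section.

\begin{cor}\label{apps}
\begin{itemize}
\item[(i).] A connected sum of non-orderable contact manifolds is non-orderable.
\item[(ii).] If the negative boundary of a flexible Weinstein cobordism of
dimension at least six is non-orderable or empty, then its positive boundary is
non-orderable.
\item[(iii).] Every open book with flexible Weinstein pages of dimension at
least six is non-orderable.
\item[(iv).] Every closed connected orderable contact manifold $M^{2n+1}$
contains a flag $M^1\subset M^3\subset\dots\subset M^{2n+1}$ of closed connected
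orderable contact submanifolds.
\end{itemize}
\end{cor}

Statement (iii) was asked by Courte and Massot \cite{CoM}. Hedicke and Shelukhin
\cite{HS} expected it, as well as (ii) when the negative boundary is empty.

The proofs use no holomorphic curves, and they borrow several ideas. Sets on
which a contractible loop is positive were studied by Uljarevi\'c \cite{Ul}. The
conjugation in Proposition \ref{criterion} is that of Burago, Ivanov and
Polterovich \cite{BIP}, applied to Darboux balls in place of commutators. The
use of skeleta comes from \cite{CoM,HS}, and spreading positivity by conjugation
goes back to \cite{EP}. Lemma \ref{usher} adapts Usher's argument with the rigid
locus \cite{Us}; see \cite{RZ,DRS} for contact versions, and \cite{Na} for loose
isotopies of small energy. The successive choice of scales in Proposition
\ref{track} is in the spirit of \cite{Liu}.

\textbf{Organisation of the paper:} Section 1 fixes notation and states the
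results we quote. Section 2 gives a criterion for non-orderability and proves
Theorem \ref{binding}. Section 3 proves Theorems \ref{confine} and
\ref{surgery}. Section 4 contains the applications and the limits of the method.

\section{Basic definitions}

\subsection{Positive loops}

Fix a contact form $\alpha$, with Reeb flow $R_t$. The \emph{Hamiltonian} of a
contact isotopy $f_t$ is the function $F_t$ with
$F_t\circ f_t=\alpha(\partial_tf_t)$. If $g^*\alpha=e^u\alpha$, then
$gf_tg^{-1}$ has Hamiltonian $g_*F_t=(e^uF_t)\circ g^{-1}$. If $g_t$ has
Hamiltonian $G_t$, the Hamiltonians of $f_tg_t$ and of $f_t^{-1}g_t$ are
\begin{equation}\label{ham}
F_t+(f_t)_*G_t\qquad\text{and}\qquad (f_t^{-1})_*(G_t-F_t).
\end{equation}

For an open set $O\subset M$, let $\Cont(O)$ be the group of time-one maps of
contact isotopies with compact support in $O$. Let $\tCont(O)$ be the group of
homotopy classes of such isotopies with fixed endpoints. In $\tCont(M)$, write
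$f\leq g$ if $f^{-1}g$ has a non-negative representative. This relation is
transitive and bi-invariant. By \eqref{ham}, an inequality between Hamiltonians
gives the same inequality between classes. Hence every $f$ satisfies
$R_{-a}\leq f\leq R_a$ for some $a$, and every positive isotopy is
$\geq R_\eps$ for some $\eps>0$. It follows that $M$ carries a contractible
positive loop if and only if $R_\eps\leq1$ for some $\eps>0$. For disconnected
$M$, this is our definition of non-orderable.

A \emph{loop} is an isotopy which starts and ends at the identity. A
\emph{null-homotopy} of it is a smooth family $h_{s,t}$, $(s,t)\in[0,1]^2$,
equal to the identity for $s=0$ and for $t=0,1$, and to the loop for $s=1$. We
can \emph{cut off} a null-homotopy by a function $\rho$: multiply the
Hamiltonian of $s\mapsto h_{s,t}$ by $\rho$ and integrate in $s$. Provided the
flow exists, this gives a new null-homotopy $h^\rho_{s,t}$. It agrees with
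$h_{s,t}$ near every point $x$ whose path $s\mapsto h_{s,t}(x)$ stays in the
interior of $\{\rho=1\}$.

\begin{defn}[cf.\ \cite{Ul}]
A compact set $A\subset O$ is \textbf{immaterial in $O$} if some loop, with a
null-homotopy compactly supported in $O$, has positive Hamiltonian on $A$ at all
times. When $O=M$ we simply say immaterial.
\end{defn}

A small compact neighborhood of an immaterial set is immaterial.

\begin{lem}[Fragmentation]\label{frag}
Let $g_t$ be a contact isotopy with compact support in $O$, let $\mathcal U$ be
an open cover of $O$, and let $\delta>0$. The class of $g_t$ is a product
$f_m\cdots f_1$, where $f_j\in\tCont(U_j)$ and $U_j\in\mathcal U$. Moreover we
can find $0=t_0<\dots<t_m=1$ such that $f_{j-1}\cdots f_1$ is $\delta$-close to
$g_t$ for all $t\in[t_{j-1},t_j]$.
\end{lem}

\begin{proof}
Take a partition of unity $\rho_1,\dots,\rho_r$ near the support, subordinate to
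$\mathcal U$, and cut $[0,1]$ into short intervals. On each interval, let
$\phi_l$ be the isotopy generated by $(\rho_1+\dots+\rho_l)G_t$. It is
$C^0$-close to the identity, and by \eqref{ham} the isotopy
$\phi_l\phi_{l-1}^{-1}$ is supported near the support of $\rho_l$. These are the
factors. The times $t_j$ divide each short interval into $r$ parts.
\end{proof}

\subsection{Loose Legendrian embeddings}

Let $n\geq2$. A \emph{formal} Legendrian embedding is a smooth embedding,
together with a homotopy of monomorphisms from its differential to one with
Legendrian image. A smooth isotopy carries this structure along. A connected
Legendrian $\Lambda$ is \emph{loose in $O$} if $O$ contains a \emph{loose
chart}, that is, a ball $Q$ such that $(Q,Q\cap\Lambda)$ is contactomorphic to
Murphy's model. Smoothly, this model is a standard pair of balls.

\begin{thm}[{\cite[Theorems 1.2 and 1.3]{Mu}, \cite[Chapter 7]{CE}}]\label{murphy}
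Consider embeddings of a closed connected $n$-manifold in a contact manifold of
dimension $2n+1\geq5$, which may be open.
\begin{itemize}
\item[(a).] Every formal Legendrian embedding is formally isotopic to a loose
one. If it is already Legendrian, it suffices to modify it in an arbitrarily
small ball, which then contains a loose chart.
\item[(b).] A formal isotopy between two loose Legendrian embeddings is
homotopic, with fixed endpoints, to a Legendrian isotopy.
\item[(c).] Let $f_x$, $x\in D^2$, be formal Legendrian embeddings which are
Legendrian for $x\in\partial D^2$, and which coincide in a fixed loose chart.
Then the boundary loop is contractible among Legendrian embeddings.
\end{itemize}
\end{thm}

Families of Legendrian embeddings parametrized by a disk extend to families of
contactomorphisms with compact support. We use this without further comment.

\subsection{Open books and surgery}

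Let an open book with binding $B$ support $M$. An ideal Giroux form makes each
open page into a complete Liouville manifold $(V,\lambda)$. Its \emph{skeleton}
$L$ is the compact set of points which do not escape to infinity under the
Liouville flow, and $V\setminus L$ is the symplectization
$(B\times(0,\infty),r\alpha_B)$ of the binding.

\begin{prop}[{\cite[Section 2.4]{HS}, after \cite[Section 3]{CoM}}]\label{pages}
\begin{itemize}
\item[(a).] A page has a neighborhood $(V\times(-z_0,z_0),dz+\lambda)$, whose
slices are the nearby pages.
\item[(b).] If $L$ and $L'$ are the skeleta of two distinct pages, a contact
isotopy moves any given compact subset of $M\setminus L$ into any given
neighborhood of $L'$.
\end{itemize}
\end{prop}

A \emph{surgery sphere} is a parametrized isotropic sphere $S\cong\Sp^{k-1}$,
$1\leq k\leq n+1$, with a trivialization of its conformal symplectic normal
bundle. Attaching a Weinstein handle along $S$ gives a contact manifold $M_S$,
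which depends only on the isotopy class of $S$ up to contactomorphism \cite{CE}.
The Liouville flow identifies $M\setminus S$ with the complement in $M_S$ of the
belt sphere $S'$. For a neighborhood $X$ of $S$, put
$X_S=(X\setminus S)\cup S'$. The construction is local near $S$, and isotopies
compactly supported in $M\setminus S$ extend to $M_S$.

\section{Contractible positive loops on open books}

\subsection{A criterion for non-orderability}

\begin{prop}\label{criterion}
Let $M$ be closed, and let $K\subset N\subset M$ with $K$ compact and $N$ open.
Suppose that $\sigma(N)\subset K$ for some $\sigma\in\Cont(M)$, and that
$K\cup(M\setminus N)$ is immaterial. Then $M$ is non-orderable.
\end{prop}

\begin{proof}
Put $C=N\setminus K$, an open set with immaterial complement.

\emph{Step 1}. \textbf{An element supported in $C$ dominates the Reeb flow}.
Reversing time, we have a contractible loop whose Hamiltonian $H_t$ is negative
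on $M\setminus C$. Choose a function $\chi$ with compact support in $C$ such
that $\chi>H_t$ everywhere. By \eqref{ham}, its time-one flow $d$ satisfies
$d\geq R_\eps$ for some $\eps>0$.

Lift $\sigma$ to $\tCont(M)$ and choose $a$ with $R_{-a}\leq\sigma\leq R_a$.
Take an integer $p\geq(a+1)/\eps$ and put $\tau=d^{-p}\sigma$. Then
\[
\tau\leq R_{-1}\qquad\text{and}\qquad d^{2p}\tau\geq1 .
\]
As $d$ is the identity on $K$, we still have $\tau(N)\subset K$. Hence the sets
$\tau^i(C)$, $i\geq0$, are pairwise disjoint.

\smallskip
\emph{Step 2}. \textbf{We replace $C$ by disjoint Darboux balls}.
By Lemma \ref{frag}, $d^{2p}=f_m\cdots f_0$, where $m\geq1$ and $f_i$ is
supported in a Darboux ball $U_i\subset C$. Put $v_i=f_m\cdots f_{i+1}$ and
\[
v=\prod_{i=0}^{m-1}\tau^iv_i\tau^{-i},\qquad
f=\prod_{i=0}^{m}\tau^if_i\tau^{-i}.
\]
Factors with different indices have disjoint supports, so they commute. We have
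$v_0^{-1}d^{2p}=f_0$, $v_i^{-1}v_{i-1}=f_i$ and $v_{m-1}=f_m$. Therefore
\[
v^{-1}(d^{2p}\tau)v=v^{-1}\,d^{2p}\,(\tau v\tau^{-1})\,\tau=f\tau .
\]
The condition $\geq1$ is invariant under conjugation. So $f\tau\geq1$, and
$f\geq\tau^{-1}\geq R_1$.

\smallskip
\emph{Step 3}. \textbf{We shrink the balls}.
The element $f$ is supported in the disjoint Darboux balls $\tau^i(U_i)$. For
small $\kappa>0$, choose $c\in\tCont(M)$ which acts on the support in each ball
as the dilation $(x,y,z)\mapsto(\kappa x,\kappa y,\kappa^2z)$. The Hamiltonian
of $cfc^{-1}$ is $O(\kappa^2)$, so we may assume $cfc^{-1}\leq R_{1/2}$. Fix $b$
with $c^{\pm1}\leq R_b$. For every integer $j\geq1$,
\[
R_j\leq f^j\leq c^{-1}R_{j/2}\,c\leq R_{j/2+2b}.
\]
Thus $R_{j/2-2b}\leq1$, and it remains to take $j>4b$.
\end{proof}

\begin{cor}\label{skeleton}
A closed contact manifold supported by an open book is non-orderable if and only
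if the skeleton $L$ of a page is immaterial.
\end{cor}

\begin{proof}
The condition is clearly necessary. Conversely, let $A$ be an immaterial compact
neighborhood of $L$. By Proposition \ref{pages}(a), its interior contains the
skeleton $L'$ of a nearby page. Choose disjoint compact neighborhoods
$K_0,K\subset A$ of $L$ and $L'$, and put $N=M\setminus K_0$. Proposition
\ref{pages}(b) provides $\sigma$ with $\sigma(N)\subset K$, and Proposition
\ref{criterion} applies.
\end{proof}

\subsection{From the binding to the skeleton}

\begin{proof}[Proof of Theorem \ref{binding}]
Let $B_1$ be a non-orderable component of the binding $B$. The page $V$ is
connected, since $M$ is. We work in $Y=(V\times\R,dz+\lambda)$, whose Reeb flow
$R_t$ is the translation in $z$. In the first two steps there is no condition on
supports, and all maps preserve the contact form and commute with $R_t$.

\smallskip
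\emph{Step 1}. \textbf{We find loops which are almost non-negative}.
Take a null-homotopy of a positive loop on $B_1$, and extend it by the identity
to $B$. It lifts to $V\setminus L$, preserving $\lambda$, and so to
$(V\setminus L)\times\R$, preserving $z$. The lifted Hamiltonians are $r$ times
the original ones. Cut off by a function of $r$ which vanishes for $r\leq1$ and
equals $1$ for $r\geq2$. The result extends by the identity to a null-homotopy
on $Y$, and it is unchanged for large $r$.

Let $r_1$ denote $r$ on $B_1\times(0,\infty)$, extended by zero to $V$. The
Hamiltonian of the new loop does not depend on $z$, and it is at least $cr_1-C$
for some constants $c,C>0$. Let $\Delta_\kappa$ be the contactomorphism of $Y$
which multiplies $z$ by $\kappa$ and acts on $V$ by the Liouville flow at time
$\log\kappa$. Conjugation by $\Delta_\kappa$ turns the bound into
$cr_1-\kappa C$.

Fix a non-zero function $\chi$ on $V$, with compact support and
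$0\leq\chi\leq cr_1$. We have shown that for every $\eps>0$ there is a
contractible loop on $Y$ with Hamiltonian at least $\chi-\eps$.

\smallskip
\emph{Step 2}. \textbf{We spread the positivity over the skeleton}.
Hamiltonian diffeomorphisms act transitively on $V$, and $L$ is compact. So
there are compactly supported ones $\psi_1,\dots,\psi_m$ such that the functions
$\chi_j=\chi\circ\psi_j^{-1}$ satisfy $\sum_j\chi_j>0$ on $L$. Let $\phi_j^t$ be
the contact flow of $\chi_j$ on $Y$. For $\delta\in(0,1]$, the isotopy
$\phi_1^{\delta t}\cdots\phi_m^{\delta t}$ has Hamiltonian
\[
\delta\sum_j\chi_j\circ(\phi_1^{\delta t}\cdots\phi_{j-1}^{\delta t})^{-1}.
\]
Fix $\delta$ so small that this is at least some $\mu>0$ on $L\times\R$ for all
$t\in[0,1]$. Then fix $\eps<\mu/m$.

Conjugating the loop of Step 1 by a lift of $\psi_j$ gives a contractible loop
$\ell^j_t$ with Hamiltonian at least $\delta\chi_j-\eps$. By \eqref{ham} we can
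write $\ell^j_t=R_{-\eps t}\,\phi_j^{\delta t}\,q^j_t$, where $q^j_t$ is
non-negative. Put
\[
\ell_t=R_{-m\eps t}\;\phi_1^{\delta t}\cdots\phi_m^{\delta t}\;
q^m_t\cdots q^1_t .
\]
Since $R_t$ commutes with all factors, we can group the two middle terms with
$R_{-\eps t}$ to form $\ell^m_t$, and contract this loop. We then contract
$\ell^{m-1}_t$, and so on. Hence $\ell_t$ is a contractible loop. By
\eqref{ham}, its Hamiltonian is at least $\mu-m\eps>0$ on $L\times\R$.

\smallskip
\emph{Step 3}. \textbf{We move the loop into $M$}.
Let $h_{s,t}$ be a null-homotopy of $\ell_t$. Cut it off by a compactly
supported function equal to $1$ near all the sets
$h_{s,t}\ell_t^{-1}(L\times\{0\})$. This does not change the Hamiltonian of the
loop on $L\times\{0\}$. The map $\Delta_\kappa$ preserves $L\times\{0\}$, and
for small $\kappa$ it carries the support into $V\times(-z_0,z_0)$. By
Proposition \ref{pages}(a), the skeleton is immaterial in $M$. Corollary
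\ref{skeleton} finishes the proof.
\end{proof}

\section{Contractible positive loops after surgery}

\subsection{Thin sets}

\begin{defn}
A \textbf{plaque} is a compact subset of a Darboux chart
$U\subset\R^{2n}\times\R$ which lies in $\Sigma\times\R$, where
$\Sigma\subset\R^{2n}$ is a submanifold of dimension at most $n$ with no
non-empty open Lagrangian subset. A finite union of plaques is \textbf{thin}.
\end{defn}

Compact subsets of thin sets are thin, and so are their images under
contactomorphisms.

\begin{lem}\label{reebthin}
Let $E\subset M$ be a closed submanifold and $\beta$ a contact form whose Reeb
field is nowhere tangent to $E$. Assume that $\dim E<n$, or that $\dim E=n$ and
$d\beta|_E$ does not vanish on any open subset. Then the set swept out by $E$
under the Reeb flow of $\beta$ in a bounded time is thin.

These hypotheses hold if $E$ is isotropic and $\dim E<n$. They hold for a
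residual set of embeddings if $\dim E=n\geq2$.
\end{lem}

\begin{proof}
In a Darboux chart for $\beta$, the Reeb field is $\partial_z$. A small piece of
$E$, or of its image under the flow, projects diffeomorphically onto a
submanifold $\Sigma\subset\R^{2n}$. The symplectic form on $\Sigma$ pulls back
to $d\beta|_E$. Compactness gives the first claim.

A Reeb field is never tangent to an isotropic submanifold. For $\dim E=n$,
tangency is a condition of codimension $n+1$ on $1$-jets, so it is generically
avoided. If $n\geq2$, it is an open and dense condition that $d\beta$ should not
vanish identically on a given ball in $E$. Apply this to a countable basis.
\end{proof}

\begin{lem}\label{usher}
Let $T$ be thin, $O$ open, $f\in\Cont(O)$ and $\eps>0$. There is a contact
isotopy $k_t$, compactly supported in $O$, whose Hamiltonian is less than $\eps$
in absolute value, and such that $k_1=f$ on $T$.
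\end{lem}

\begin{proof}
Let $\mathcal V_\eps\subset\Cont(O)$ be the set of time-one maps of such
$\eps$-small isotopies. It is symmetric, by time reversal, and
$\mathcal V_{\eps/3}\mathcal V_{\eps/3}\subset\mathcal V_\eps$, by
concatenation. Conjugation by a fixed element multiplies $\eps$ by a bounded
factor. So these sets define a group topology on $\Cont(O)$. The closure
$\mathcal C$ of $\Cont(O\setminus T)$ is a subgroup, and it suffices to prove
that $\mathcal C=\Cont(O)$.

Let $X$ be the set of points of $O$ which have no neighborhood $U$ with
$\Cont(U)\subset\mathcal C$. It is closed in $O$, contained in $T$, and
invariant under $\mathcal C$. By Lemma \ref{frag},
$\Cont(O\setminus X)\subset\mathcal C$. So we must show that $X$ is empty.

Let $H$ have compact support in $O$ and vanish on $X$. Then $H$ is a uniform
limit of functions with compact support in $O\setminus X$. By the second formula
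in \eqref{ham}, the flow of $H$ lies in $\mathcal C$. Hence it preserves $X$.

Suppose $X\neq\emptyset$, and cover it by a minimal collection of plaques. Some
point $x\in X$ belongs to only one of them. Near $x$ we then have
$X\subset\Sigma\times\R$. Write $\pi$ for the projection to $\R^{2n}$. Let
$h_1,\dots,h_c$ be independent functions defining $\Sigma$ near $\pi(x)$, where
$c=2n-\dim\Sigma\geq n$. Cut off outside a small neighborhood of $x$, they are
contact Hamiltonians vanishing on $X$. Near $x$, their flows project to the
Hamiltonian flows of the $h_i$ on $\R^{2n}$.

Apply these $c$ flows to $x$ in turn, for small times. We remain in $X$, and we
obtain a $c$-dimensional disk in $\Sigma$. Thus $c=n$ and the disk is open in
$\Sigma$. Each of its points is the projection of a point of $X$ near $x$, so
the Hamiltonian fields of the $h_i$ are tangent to $\Sigma$ there. These fields
span the symplectic orthogonal of $T\Sigma$. The disk is therefore Lagrangian,
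which is a contradiction.
\end{proof}

\begin{lem}\label{follow}
Let $T$ be thin, $\phi^u$ a contact flow, and $a,\eps,\delta>0$. There is a
smooth path of contactomorphisms $\Phi^u$, $|u|\leq a$, with $\Phi^0=id$, whose
Hamiltonian is less than $\eps$ in absolute value, and such that
$\mathrm{dist}(\Phi^u(y),\phi^u(y))<\delta$ for all $y\in T$ and all $u$.
\end{lem}

\begin{proof}
We treat $u\in[0,a]$; negative times are similar. Apply Lemma \ref{frag}, with
precision $\delta/2$, to a cover by sets of diameter less than $\delta/2$. This
gives factors $f_j$, open sets $U_j$ and times $u_j$. By Lemma \ref{usher},
there is an isotopy supported in $U_j$, with arbitrarily small Hamiltonian,
whose endpoint agrees with $f_j$ on the thin set $f_{j-1}\cdots f_1(T)$. Run it
during $[u_{j-1},u_j]$, stationary near both ends. The resulting path satisfies
$\Phi^{u_j}=f_j\cdots f_1$ on $T$. During each interval, it moves points by less
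than $\delta/2$.
\end{proof}

\subsection{Loops which almost fix a submanifold}

\begin{prop}\label{track}
Let $M$ be closed and non-orderable. Let $S$ be a closed submanifold, either
isotropic of dimension less than $n$, or of dimension $n\geq2$, and let $O$ be a
neighborhood of $S$. There are a submanifold $E$, equal to $S$ in the first case
and arbitrarily $C^\infty$-close to $S$ in the second, and a null-homotopy
$h_{s,t}$ of a positive loop, such that $h_{s,t}(E)\subset O$ for all $s,t$.
\end{prop}

\begin{proof}
Choose $\eta>0$ such that $O$ contains the $3\eta$-neighborhood of $S$.

\medskip
\textbf{A. Construction of the loop}

\smallskip
\emph{Step 1}. \textbf{We reduce to finitely many Reeb flows}.
We claim that there is a positive loop of the form
\[
g_t=\Psi(\tau^0(t)),\qquad \Psi(u)=\phi_1^{u_1}\cdots\phi_m^{u_m},
\]
where the $\phi_i$ are Reeb flows of contact forms, and
$\tau^0:[0,1]\to\R^m$ is smooth with $\tau^0(0)=\tau^0(1)=0$.

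Indeed, take a null-homotopy of a positive loop. Its Hamiltonian in the
$s$-direction vanishes for $t=0,1$. Approximate it in the $C^\infty$-topology by
a finite sum $\sum_ja_j(s,t)H_j$, where $a_j(s,0)=a_j(s,1)=0$. Every function is
a difference of positive ones, so we can take $H_j>0$, and then $H_j$ generates
a Reeb flow. Integrate in $s$ by the Lie--Trotter formula. That is, divide
$[0,1]$ into $l$ equal parts and, on the part starting at $s$, compose the flows
of the $H_j$ for the times $a_j(s,t)/l$. As the approximation improves and
$l\to\infty$, these products converge to the original loop in
$C^1([0,1]\times M)$. Positivity is an open condition in this topology, which
proves the claim.

\smallskip
\emph{Step 2}. \textbf{We make the traces of $E$ thin}.
Approximate $\tau^0$ uniformly by a smoothly parametrized loop $\tau$, based at
$0$, which runs along finitely many segments parallel to the coordinate axes. We
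ask that
\begin{equation}\label{close1}
\Psi(u)^{-1}\Psi(\tau(t))\ \text{ be $\eta$-close to the identity for all }
u\in[\tau^0(t),\tau(t)].
\end{equation}
For $1\leq i\leq m$, put
\[
T_i=\bigcup_t\phi_{i+1}^{\tau_{i+1}(t)}\cdots\phi_m^{\tau_m(t)}(E),
\]
so that $T_m=E$. Along one segment of $\tau$, the map in this formula is
constant or has the form $a\,\phi_j^u\,b=ab\,(b^{-1}\phi_j^ub)$, with fixed
contactomorphisms $a$ and $b$. Here $b^{-1}\phi_j^ub$ is again a Reeb flow. Only
finitely many contact forms arise, and they do not depend on $E$. By Lemma
\ref{reebthin}, we can choose $E$ as in the statement, within $\eta$ of $S$, so
that every $T_i$ is thin.

\smallskip
\emph{Step 3}. \textbf{We follow the loop on $E$ with a small Hamiltonian}.
Choose paths $\Phi_1^u,\dots,\Phi_m^u$, in this order, by applying Lemma
\ref{follow} to $\phi_i$ and $T_i$, with $a=\max|\tau|$ and with constants
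$\eps_i,\delta_i$. Put
\[
\Phi(u)=\Phi_1^{u_1}\cdots\Phi_m^{u_m},\qquad k_t=\Phi(\tau(t)).
\]
By \eqref{ham}, the Hamiltonian of the loop $k_t$ is a sum of $m$ terms. The
$i$-th term is bounded by $C_i\eps_i$, where $C_i$ depends only on $\tau$ and on
$\Phi_1,\dots,\Phi_{i-1}$. So we can choose the $\eps_i$ to make this
Hamiltonian smaller than that of $g_t$ everywhere. Then $g_t^{-1}k_t$ is a
negative loop.

Let $\Gamma\subset\R^m$ be the set of points
\[
u=(0,\dots,0,s\tau_j(t),\tau_{j+1}(t),\dots,\tau_m(t)),
\qquad 1\leq j\leq m,\quad s,t\in[0,1].
\]
For $u\in\Gamma$ and $y\in E$, pass from $\Psi(u)y$ to $\Phi(u)y$ by replacing
$\phi_i$ with $\Phi_i$ for $i=1,\dots,m$ in turn. For $i<j$ nothing changes. For
$i\geq j$, the factor being replaced is evaluated at a point of $T_i$. It is
followed by $\Phi_1^{u_1}\cdots\Phi_{i-1}^{u_{i-1}}$, a compact family which has
already been chosen. By uniform continuity, we can choose the $\delta_i$ so that
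\begin{equation}\label{close2}
\mathrm{dist}\bigl(\Psi(u)^{-1}\Phi(u)y,\,y\bigr)<\eta
\qquad\text{for all }u\in\Gamma,\ y\in E .
\end{equation}

\medskip
\textbf{B. Contractibility}

\smallskip
We contract $g_t^{-1}k_t=\Psi(\tau^0(t))^{-1}\Phi(\tau(t))$ in two stages. First
deform $\tau^0$ linearly to $\tau$. By \eqref{close1} and \eqref{close2}, the
maps in this homotopy move the points of $E$ by less than $2\eta$. We reach the
loop $\Psi(\tau(t))^{-1}\Phi(\tau(t))$. Now shrink the coordinates
$\tau_1,\dots,\tau_m$ to zero, one after the other. This takes place in
$\Gamma$, so \eqref{close2} applies, and it ends at the constant loop. Thus the
images of $E$ stay in $O$ throughout. Reversing $t$ makes the loop positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{confine}]
Take $E$ and $h_{s,t}$ from Proposition \ref{track}. Choose a neighborhood $O_1$
of $E$ with $h_{s,t}(\overline{O_1})\subset O$ for all $s,t$. Let $\rho$ have
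compact support in $O$ and equal $1$ near all these sets. The null-homotopy
$(h^\rho_{s,t})^{-1}h_{s,t}$ is the identity on $O_1$. By \eqref{ham}, the
Hamiltonian of its loop agrees with that of $h_{1,t}$ outside $O$. If
$\dim S<n$, then $E=S$ and we are done.

Suppose $S$ is loose in $O$. The small smooth isotopy from $S$ to $E$ makes $E$
a formal Legendrian. Theorem \ref{murphy}(a), applied in $O_1$, gives a loose
Legendrian $S_1\subset O_1$ which is formally isotopic to $S$ in $O$. By Theorem
\ref{murphy}(b), some element of $\Cont(O)$ takes $S_1$ to $S$. Conjugate the
null-homotopy by this element.
\end{proof}

\subsection{The two sides of a surgery}

Theorem \ref{confine} gives a loop which is positive far from the surgery. To
apply Proposition \ref{criterion}, we also need a loop which is positive near
the belt sphere, and a map $\sigma$ which crosses the region in between.

We use the following model. Let
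$W=T^*\Sp^{k-1}\times\C^{n+1-k}\times\C$, with coordinates $(q,p,w,a+ib)$ and
Liouville field $p\partial_p+\frac12(w\partial_w+a\partial_a+b\partial_b)$. Put
\[
P=\{|p|^2+|w|^2+a^2+b^2=1\},\qquad Z_\pm=\{a=\pm1\}\subset P .
\]
The $Z_\pm$ are surgery spheres, and any surgery sphere of dimension $k-1$ has a
neighborhood isomorphic to one of $Z_+$. We need three facts.

\smallskip
(P1). \emph{A contact isotopy, equal to the identity near $Z_+$, moves any given
compact subset of $P\setminus Z_-$ into any given neighborhood of $Z_+$.} To see
this, let $\varrho$ be homogeneous of degree $\frac12$ on $W$ and equal to $1$
on $P$. The homogeneous extensions of $a$ and $b$, of degrees $0$ and $1$, are
$a/\varrho$ and $b\varrho$. For the right choice of sign, the contact flow of
the Hamiltonian $\pm b$ on $P$ satisfies
\[
\dot a=\{a/\varrho,b\varrho\}=1+b\,\partial_b\varrho-a\,\partial_a\varrho
=1+\frac{b^2-a^2}{1+|p|^2}\geq1-a^2 .
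\]
Now cut off the Hamiltonian near $Z_+$.

(P2). \emph{Surgery along $Z_+$ gives the standard sphere.} Indeed $W$ is a ball
with one handle of index $k-1$, whose belt sphere meets $Z_+$ transversely in
one point. So the two handles cancel \cite[Chapter 12]{CE}.

(P3). \emph{If $k=n+1\geq3$, each of $Z_+$ and $Z_-$ is loose in $P$}
\cite{CaM,CMP}. Each is the zero section of a page in the open book with page
$T^*\Sp^n$ and trivial monodromy.

\begin{lem}\label{inner}
Let $S_1$ be a surgery sphere, subcritical or of dimension $n\geq2$, and let $O$
be a neighborhood of it. There are a surgery sphere $S$ and a compact
neighborhood $K\subset O$ of $S$ such that $K_S$ is immaterial in $O_S$. In the
subcritical case $S=S_1$. In the Legendrian case, $S$ is loose in the interior
of $K$ and formally isotopic to $S_1$ in $O$.
\end{lem}

\begin{proof}
We may assume that $S_1=Z_+$ and $O\subset P\setminus Z_-$. The data we seek,
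including the null-homotopy and the formal isotopy, lie in a compact set. By
(P1), it is therefore enough to treat $O=P\setminus Z_-$.

In the subcritical case, let $S=Z_+$ and let $K\subset O$ be any compact
neighborhood of it.

In the Legendrian case, let $Q$ be a compact loose chart for $Z_-$. The pair
$(Q,Q\cap Z_-)$ is smoothly standard. So a smooth isotopy preserving $Z_-$
shrinks $Q$ close to a point of $Z_-$, and its inverse moves $Z_+$ off $Q$
inside $O$. By Theorem \ref{murphy}(a), there is a Legendrian $S$, loose in
$O\setminus Q$, which is formally isotopic to $Z_+$ in $O$. By (P3) and Theorem
\ref{murphy}(b), it is Legendrian isotopic to $Z_+$ in $P$. Let
$K\subset O\setminus Q$ be a compact neighborhood of $S$ and of one of its loose
charts.

In both cases $P_S$ is the standard sphere by (P2), so it is non-orderable by
Theorem \ref{known}(i). Moreover $Z_-$ is flexible in $P_S\setminus K_S$.
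Theorem \ref{confine} says that $K_S$ is immaterial in $P_S\setminus Z_-=O_S$.
\end{proof}

A \emph{standard neighborhood} $N$ of a surgery sphere $S_0$ is one of the form
$\{a>1-\delta\}$, where the identification with $P$ extends to a neighborhood of
$\overline N$. The flow in (P1) maps $\overline N$ into itself. Hence
\begin{equation}\label{shrink}
\text{\emph{elements of $\Cont(M\setminus S_0)$ move $N$ into any neighborhood
of $S_0$.}}
\end{equation}

\begin{lem}\label{squeeze}
Let $S_0$ be a Legendrian sphere which is loose in $M$, with standard
neighborhood $N$. Let $S$ be loose in an open set $O\subset N$ and formally
isotopic to $S_0$ in $N$. Then $\sigma(N)\subset O$ for some
$\sigma\in\Cont(M\setminus S)$.
\end{lem}

\begin{proof}
Let $f_0$ and $f$ parametrize $S_0$ and $S$, and let $\gamma$ be a formal
isotopy in $N$ from $f_0$ to $f$. We construct a contact isotopy $\psi_u$ of $M$
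with $\psi_1(N)\subset O$, and then improve it while keeping this property. The
sign $\simeq$ means homotopy of formal isotopies with fixed endpoints.

\smallskip
\emph{Step 1}. \textbf{We make $\psi_uf$ a formally contractible loop}.
Theorem \ref{murphy}(b) gives a contact isotopy $\psi_u$ with
$\psi_uf_0\simeq\gamma$. Composing it on the right with an isotopy from
\eqref{shrink}, we may assume $\psi_1(N)\subset O$. The square $\psi_u\gamma(v)$
shows that
\[
\gamma*(\psi_uf)\simeq(\psi_uf_0)*(\psi_1\gamma),
\qquad\text{hence}\qquad \psi_uf\simeq\psi_1\gamma .
\]
Now $\psi_1\gamma$ is a formal isotopy in $O$ from $f$ to $\psi_1f$, and both
ends are loose in $O$. By Theorem \ref{murphy}(b) in $O$, we have
$\psi_1\gamma\simeq b_uf$ for a contact isotopy $b_u$ supported in $O$. Replace
$\psi_u$ by $b_u^{-1}\psi_u$. Then $\psi_uf$ is a loop, and it bounds a disk
$(f_x)_{x\in D^2}$ of formal Legendrian embeddings.

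\smallskip
\emph{Step 2}. \textbf{We fix everything near a point}.
Let $D\subset\Sp^n$ be a small disk with center $q$. The spaces of Legendrian
and of formal Legendrian embeddings of $D$ are both equivalent to the space of
Legendrian frames in $\xi$. So we can deform the family, relative to
$\partial D^2$, until every $f_x$ is Legendrian on $D$. Extend the $f_x|_D$ to
contactomorphisms $\theta_x$ with $\theta_xf=f_x$ on $D$, equal to the identity
at the base point of $\partial D^2$. Compose $f_x$ with $\theta_x^{-1}$, and do
the same to $\psi_u$ along $\partial D^2$. This leaves $\psi_1$ unchanged, and
now $f_x=f$ on $D$ for all $x$.

Choose a ball $U\subset O$ around $f(q)$ which meets each $f_x(\Sp^n)$ only
inside $f(D)$. The isotopy $\psi_u$ fixes $f(D)$ pointwise. Cutting off its
Hamiltonian gives an isotopy $\nu_u$, supported in $U$, which also fixes $f(D)$
pointwise and agrees with $\psi_u$ near $f(q)$. Replace $\psi_u$ by
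$\nu_u^{-1}\psi_u$. The loop $\psi_uf$ does not change, and $\psi_u$ is now the
identity on a smaller ball $U'$ around $f(q)$.

\smallskip
\emph{Step 3}. \textbf{We contract the loop}.
By Theorem \ref{murphy}(a), modify $f$ inside $U'$ to a Legendrian embedding
$f'$ which has a loose chart in $U'$ and is formally isotopic to $f$ in $O$.
Make the same modification to every $f_x$. The new family has a fixed loose
chart, and its boundary is $\psi_uf'$. By Theorem \ref{murphy}(c), this loop
bounds a disk of Legendrian embeddings.

Extend that disk to contactomorphisms and correct $\psi_u$ as in Step 2. Then
$\psi_u$ fixes $S^*=f'(\Sp^n)$ pointwise, and $\psi_1$ is unchanged. A further
correction by a cut-off supported in $O$ makes $\psi_u$ the identity near $S^*$.
Thus $\psi_1\in\Cont(M\setminus S^*)$ and $\psi_1(N)\subset O$. By Theorem
\ref{murphy}(b), some $e\in\Cont(O)$ takes $S$ to $S^*$. It preserves $N$ and
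$O$, so $\sigma=e^{-1}\psi_1e$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surgery}]
Let $S_0$ be the surgery sphere and $N$ a standard neighborhood of it. If $S_0$
is subcritical, put $S_1=S_0$. Otherwise, let $S_1$ be loose in $N$ and formally
isotopic to $S_0$ in $N$.

By Theorem \ref{confine}, there is a loop $\ell_t$ which is positive on
$M\setminus N$, with a null-homotopy equal to the identity on a neighborhood
$O\subset N$ of $S_1$. Apply Lemma \ref{inner} to $S_1$ and $O$. We obtain
$S\subset K\subset O$ and a loop $\ell'_t$, supported and contractible in $O_S$,
which is positive on $K_S$. Both loops are defined on $M_S$, and their supports
are disjoint. Their product shows that $K_S\cup(M_S\setminus N_S)$ is immaterial
in $M_S$.

There is $\sigma\in\Cont(M\setminus S)$ with $\sigma(N)\subset K$. This follows
from \eqref{shrink} in the subcritical case, and from Lemma \ref{squeeze} in the
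Legendrian case. It extends to an element of $\Cont(M_S)$ which sends $N_S$ into
$K_S$. By Proposition \ref{criterion}, $M_S$ is non-orderable.

Finally, $S$ is either equal to $S_0$ or Legendrian isotopic to it, by Theorem
\ref{murphy}(b). So $M_S$ is contactomorphic to $M_{S_0}$.
\end{proof}

\section{Applications}

\subsection{Connected sums, cobordisms and flexible pages}

Recall that a Weinstein cobordism of dimension at least six is \emph{flexible}
if it is built from its negative boundary by attaching handles one at a time,
each of them subcritical or attached along a loose Legendrian sphere
\cite{CE,CMP}.

\begin{proof}[Proof of Corollary \ref{apps}]
(i). The connected sum is surgery along a $0$-sphere in the disjoint union, so
Theorem \ref{surgery} applies.

(ii). A handle of index $0$ adds a standard sphere to the boundary, and this
sphere is non-orderable. Every other handle is covered by Theorem \ref{surgery}.

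(iii). The binding bounds a flexible domain, so it is non-orderable by (ii).
Apply Theorem \ref{binding}.

(iv). Every closed contact manifold of dimension at least three has a supporting
open book \cite{Gi,BHH}. By Theorem \ref{binding}, each component of the binding
is orderable. Choose one component and repeat.
\end{proof}

In all the manifolds of (i)--(iii), every closed Legendrian lies in a
contractible positive loop, whether it is loose or not. These manifolds also
fail to be strongly orderable in the sense of \cite{Liu}.

\subsection{Sharpness and open questions}

\begin{ex}
The converse of Theorem \ref{binding} is false. The standard sphere
$\Sp^{2n+1}$ has an open book with page $T^*\Sp^n$, and its binding
$ST^*\Sp^n$ is orderable \cite{CN}.
\end{ex}

\begin{ex}
Looseness cannot be dropped from Theorem \ref{surgery}. Surgery along the
Legendrian unknot in $\Sp^{2n+1}$ gives $ST^*\Sp^{n+1}$, which is orderable. Nor
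can ``loose'' be replaced by ``stabilized'' in dimension three. Surgery along
the once stabilized unknot in $\Sp^3$ gives the standard lens space $L(3,1)$,
which is orderable \cite{GKPS}.
\end{ex}

Our argument stops in dimension three because a moving knot sweeps out a
surface, and a surface in a contact $3$-manifold is never thin. We do not know
the answer to either of the following questions.

\begin{quest}
Does Legendrian surgery preserve non-orderability in dimension three, when the
knot has been stabilized many times with both signs?
\end{quest}

\begin{quest}
Is every orderable contact manifold strongly orderable?
\end{quest}

\end{document}
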